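\documentclass[a4paper,10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks]{hyperref}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\LL}{\mathbb L}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\m}{\mathfrak m}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\KVar}{K_0(\mathrm{Var})}
\newcommand{\pair}[2]{\langle #1,#2\rangle}
\newcommand{\To}{\longrightarrow}

\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}

\begin{document}

\title{L-equivalent K3 surfaces and derived equivalence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that L-equivalent complex projective K3 surfaces are always isogenous,
and that they are derived equivalent whenever the Hodge endomorphisms of the
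transcendental lattice form a maximal order. Real and complex multiplication are
both allowed. We also treat a class of non-maximal orders.

\vspace{5pt}
\noindent
\emph{MSC2020 classes: 14J28, 14F08, 14C30.}
\end{abstract}

\maketitle

\section{Introduction and result}

Let $\KVar$ be the Grothendieck ring of complex varieties, and let $\LL$ be the
class of the affine line. Two smooth projective varieties $X$ and $Y$ are called
\emph{L-equivalent} if
$$\LL^k\big([X]-[Y]\big)=0$$
for some $k\geq 0$. Suppose that $X$ is a projective K3 surface, with
transcendental lattice $T_X\subset H^2(X,\Z)$, and consider the rings of Hodge
endomorphisms
$$\cO=\End(T_X), \qquad E=\End(T_X\otimes\Q).$$
By a theorem of Zarhin \cite{Zar}, $E$ is a totally real field or a CM field.
The ring $\cO$ has finite index in the ring of integers $\cO_E$.

\begin{thm}\label{thm.main}
Let $X$ and $Y$ be L-equivalent complex projective K3 surfaces.
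\begin{enumerate}
\item[(i)] $X$ and $Y$ are isogenous, that is, there is a Hodge isometry
$H^2(X,\Q)\cong H^2(Y,\Q)$.
\item[(ii)] If $\cO=\cO_E$, then $X$ and $Y$ are derived equivalent.
\item[(iii)] They are also derived equivalent if $E$ is totally real, the index
$[\cO_E:\cO]$ is odd, and each maximal ideal of $\cO$ lies under exactly one
prime of $\cO_E$.
\end{enumerate}
\end{thm}

L-equivalence was introduced by Kuznetsov and Shinder \cite{KS}. The first
examples of non-isomorphic L-equivalent K3 surfaces \cite{HL,IMOU,KS} were all
Fourier--Mukai partners, which raises the question of whether L-equivalent K3
surfaces must be derived equivalent. Theorem \ref{thm.main} does not answer this
in full: some non-maximal orders remain, and we describe what is left in Section
\ref{sect.remark}. It does answer the twisted form of the question for every K3
surface. Indeed, Huybrechts \cite{Huy} has shown that isogenous K3 surfaces are
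connected by a chain of derived equivalences of twisted K3 surfaces, and have
isomorphic rational Chow motives.

The closest earlier results are due to Efimov and Meinsma. Efimov \cite{Efi}
observed that L-equivalent varieties have the same class in the split
Grothendieck group of integral Hodge structures. Meinsma \cite{Mei} used this to
answer the question for very general K3 surfaces, for which $\cO=\Z$. That
invariant forgets the cup product, so an isomorphism $T_X\cong T_Y$ obtained from
it may rescale the intersection form by an element of $E$. Parts (i) and (ii)
require control of this element, and part (ii) is where we go beyond $\cO=\Z$ to
maximal orders in arbitrary fields.

We obtain this control from a motivic measure. To a variety $W$ we attach the
lattice of Hodge morphisms from $T_X$ to the cohomology of $W$, and take its
determinant together with the form induced by Poincar\'e duality. The summands in
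the blow-up formula are not orthogonal, but the pairing between them is
triangular, which is enough for determinants. Other measures built from
Poincar\'e duality appear in \cite{BSY}. Like them, ours is constructed from
Bittner's presentation of $\KVar$ \cite{Bit}. The proof occupies Section
\ref{sect.proof}, and uses only the weaker hypothesis that $[X]-[Y]$ is divisible
by $\LL-1$.

\section{Proof}\label{sect.proof}

\subsection{Determinant measures}\label{sect.measures}

By a \emph{Hodge lattice} we mean a finitely generated free abelian group with a
polarizable Hodge structure of weight zero. The symbols $\Hom$ and $\End$ always
refer to morphisms of Hodge structures. A \emph{pairing} of Hodge lattices is a
morphism $\beta\colon H\otimes H'\to\Z$, with no symmetry assumed. It is
\emph{perfect} if it identifies $H'$ with the dual of $H$. A subscript $\Q$ or $p$
denotes the tensor product with $\Q$ or $\Z_p$.

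For a smooth connected projective variety $W$ we have the Hodge lattice
$$H(W)=\bigoplus_i H^{2i}\big(W,\Z(i)\big)/\mathrm{torsion}.$$
By Poincar\'e duality it carries the perfect pairing
$$\pair{x}{y}=(-1)^i\int_W x\cup y, \qquad x\in H^{2i}.$$

Let $A$ be a Dedekind domain or a field, equipped with an involution, and let $K$
be its field of fractions. Consider pairs $(I,h)$, where $I$ is an invertible
$A$-module and $h\colon I\times I\to K$ is a non-zero sesquilinear form. Their
isomorphism classes form an abelian group $\cP(A)$ under tensor product. The
class of $(I,h)$ is trivial exactly when $I$ has a generator $f$ with $h(f,f)=1$.

A \emph{multiplicity functor} over $A$ will mean an additive functor $F$ from
Hodge lattices to finitely generated projective $A$-modules, together with a
sesquilinear map
$$F\beta\colon F(H)\times F(H')\To K$$
for each pairing $\beta\colon H\otimes H'\to\Z$. We require that $F\beta$ is
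additive in $\beta$, is compatible with pulling back $\beta$ along morphisms in
either variable, and is non-degenerate over $K$ when $\beta$ is perfect. Given
such a functor, we apply it to $H(W)$ and its pairing and take the top exterior
power. This gives an element
$$\delta_F(W)=\big(\det F(H(W)),\ \det F\pair{\ }{\ }\big)\ \in\ \cP(A).$$

\begin{lem}\label{lem.measures}
Let $X$ and $Y$ be smooth connected projective varieties such that $[X]-[Y]$ is
divisible by $\LL-1$. Then:
\begin{enumerate}
\item[(a)] $H(X)\oplus M\cong H(Y)\oplus M$ for some Hodge lattice $M$;
\item[(b)] $\delta_F(X)=\delta_F(Y)$ for every multiplicity functor $F$.
\end{enumerate}
\end{lem}

Part (a) is an ungraded form of Efimov's observation. We prove the lemma in
Section \ref{sect.calculations}. It applies to L-equivalent varieties, since for
them $[X]-[Y]=(1-\LL^k)([X]-[Y])$.

\subsection{Isogeny}\label{sect.isogeny}

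From now on $X$ and $Y$ are as in Theorem \ref{thm.main}. We write
$T\subset H(X)$ and $T'\subset H(Y)$ for their transcendental lattices, twisted
into weight zero. The pairing $\pair{\ }{\ }$ is symmetric on $H(X)$ and $H(Y)$,
and on $T$ and $T'$ it is minus the intersection form. The Hodge structures
$T_\Q$ and $T'_\Q$ are simple and non-trivial, and their orthogonal complements
are sums of copies of the trivial Hodge structure $\Q$. The adjoint $\bar e$ of
an element $e\in E$ is its complex conjugate \cite{Zar}.

Polarizable rational Hodge structures form a semisimple category. So Lemma
\ref{lem.measures}(a) gives $H(X)_\Q\cong H(Y)_\Q$, and hence
$T_\Q\cong T'_\Q$ as Hodge structures. We need to find an isomorphism which
respects the forms.

The field $E$ acts on $\Hom(T_\Q,H_\Q)$ by precomposition. Let $F(H)$ be the
$\cO_E$-submodule generated by $\Hom(T,H)$. It is finitely generated and
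torsion-free, hence projective, and $F$ is an additive functor. Given a pairing
$\beta\colon H\otimes H'\to\Z$ and elements $g\in F(H)$ and $g'\in F(H')$, there
is a unique $e\in E$ such that
$$\beta(gs,g't)=\pair{s}{et} \qquad\text{for all } s,t\in T_\Q.$$
We set $F\beta(g,g')=e$. This is sesquilinear, additive in $\beta$, and
compatible with pull-back.

Suppose that $\beta$ is perfect and $g'\neq0$. Since $T_\Q$ is simple, $g'$ has
a retraction $r\colon H'_\Q\to T_\Q$. Since $\beta$ is perfect, there is a
morphism $g\colon T_\Q\to H_\Q$ with $\beta(gs,y)=\pair{s}{ry}$ for all $s$ and
$y$, and then $F\beta(g,g')=1$. The same argument works in the other variable.
So $F$ is a multiplicity functor over $\cO_E$.

The module $F(H(X))$ is free of rank one, generated by the inclusion of $T$, and
this generator has square $1$. Therefore $\delta_F(X)$ is trivial, and by Lemma
\ref{lem.measures}(b) so is $\delta_F(Y)$. The module $F(H(Y))$ also has rank
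one, and $\Hom(T,H(Y))=\Hom(T,T')$ because $T'$ is primitive. So the triviality
of $\delta_F(Y)$ says that there is a Hodge \emph{isometry}
$f\colon T_\Q\to T'_\Q$ with
\begin{equation}\label{eq.generator}
\Hom(T,T')\cdot\cO_E=f\cdot\cO_E .
\end{equation}

The quadratic spaces $H^2(X,\Q)$ and $H^2(Y,\Q)$ are isometric, so by Witt's
theorem $f$ extends to an isometry between them. The orthogonal complements of
$T_\Q$ and $T'_\Q$ are of type $(1,1)$, so any such extension respects the Hodge
structures. This proves part (i).

\subsection{Derived equivalence}\label{sect.derived}

Use $f$ to identify $T'_\Q$ with $T_\Q$, so that $T$ and $T'$ are two lattices in
one quadratic space. The derived Torelli theorem of Mukai and Orlov \cite{Orl}
states that two projective K3 surfaces are derived equivalent if and only if
their transcendental lattices are Hodge isometric. So it is enough to show that
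$T'_p=T_p$ for every prime $p$.

Fix $p$, and consider the category of Hodge lattices with morphism groups
$\Hom(H,H')_p$. Its endomorphism rings are finite $\Z_p$-algebras, hence
semiperfect, so its idempotent completion is a Krull--Schmidt category
\cite{Kra}. We may therefore cancel $M$ in Lemma \ref{lem.measures}(a), and we
obtain an invertible element
$$\gamma\in\Hom\big(H(X),H(Y)\big)_p .$$
On transcendental parts, $\gamma$ acts by an element $u\in E_p^\times$.

For any Hodge lattice $H$, let $V\subset H_\Q$ be the sum of the non-trivial
simple summands. It has a unique complement as a Hodge structure, so we can form
both the intersection $H\cap V$ and the projection of $H$ to $V$. Both
constructions are additive functors of $H$. For $H=H(X)$ they give $T$ and its
dual lattice $T^\vee$, because $H(X)$ is unimodular and $T$ is primitive. The
same holds for $Y$. Applying the two functors to $\gamma$, we find that
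\begin{equation}\label{eq.local}
T'_p=uT_p, \qquad (T'_p)^\vee=uT_p^\vee .
\end{equation}

The first equation shows that
$$\Hom(T,T')_p=\{e\in E_p : eT_p\subset T'_p\}=u\,\cO_p .$$
Comparing with \eqref{eq.generator}, we see that $u$ is a unit of $(\cO_E)_p$.
The first equation also gives $(T'_p)^\vee=\bar u^{-1}T_p^\vee$, so by the second
equation $u\bar u$ is an automorphism of $T_p^\vee$. It is self-adjoint, so it is
an automorphism of $T_p$ as well. Thus, with no hypothesis on $\cO$,
\begin{equation}\label{eq.unit}
u\in(\cO_E)_p^\times, \qquad u\bar u\in\cO_p^\times .
\end{equation}
If $p$ does not divide $[\cO_E:\cO]$, then $u\in\cO_p^\times$ and so $T'_p=T_p$.
This proves part (ii).

For part (iii) it remains to treat the odd primes. Assume that $E$ is totally
real and that $p$ is odd. The ring $\cO_p$ is the product of the complete local
rings $\widehat\cO_\m$, where $\m$ runs over the maximal ideals of $\cO$
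containing $p$. Fix one of these ideals. By \eqref{eq.unit} we have
$u^2\in\cO_p^\times$, and we claim that its image in $\cO/\m$ is a square.

To see this we use a second multiplicity functor. Let $B=\End(H(X))_p$, and write
$b\mapsto b^\dagger$ for the adjoint involution on $B$. Restricting to $T$ gives a
ring homomorphism
$$\rho\colon B\To\cO_p\To\cO/\m ,$$
whose image is a subfield $\kappa$. Since $E$ is totally real, we have
$\rho(b^\dagger)=\rho(b)$. For a Hodge lattice $H$, call an element
$g\in\Hom(H(X),H)_p$ \emph{null} if $\rho(rg)=0$ for every $r\in\Hom(H,H(X))_p$,
and put
$$G(H)=\Hom\big(H(X),H\big)_p\,\big/\,\{\text{null elements}\}.$$
This is a right $B$-module killed by $\ker\rho$, so it is a finite-dimensional
$\kappa$-vector space, and $G$ is an additive functor.

Let $\beta\colon H\otimes H'\to\Z$ be a pairing, and take $g\in\Hom(H(X),H)_p$ and
$g'\in\Hom(H(X),H')_p$. Define $g^*\in\Hom(H',H(X))_p$ and
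$g'^*\in\Hom(H,H(X))_p$ by
$$\beta(gs,y)=\pair{s}{g^*y}, \qquad \beta(x,g't)=\pair{g'^*x}{t}.$$
Then $(g^*g')^\dagger=g'^*g$, and we set
$$G\beta(g,g')=\rho(g^*g')=\rho(g'^*g).$$
The two expressions show that this vanishes when either $g'$ or $g$ is null, and
that it is $\kappa$-bilinear. It is additive in $\beta$ and compatible with
pull-back. If $\beta$ is perfect, then every element of $\Hom(H',H(X))_p$ has the
form $g^*$, and every element of $\Hom(H,H(X))_p$ has the form $g'^*$. In that
case $G\beta$ is non-degenerate by the definition of null elements. So $G$ is a
multiplicity functor over $\kappa$, with the trivial involution, and
$\delta_G$ takes values in $\cP(\kappa)=\kappa^\times/\kappa^{\times2}$.

We have $G(H(X))=B/\ker\rho=\kappa$, and the class of the identity has square
$1$. So $\delta_G(X)$ is trivial. Since $\gamma$ is invertible, $G(H(Y))$ is
one-dimensional and spanned by $\gamma$. The endomorphism $\gamma^*\gamma$
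restricts to $u^2$ on $T_p$, because $f$ is an isometry. Hence $\delta_G(Y)$ is
the class of $u^2$ modulo $\m$, and the claim follows from Lemma
\ref{lem.measures}(b).

The claim holds for each $\m$, and $p$ is odd, so by Hensel's lemma $u^2=v^2$ for
some $v\in\cO_p^\times$. Setting $\epsilon=uv^{-1}\in E_p$, we obtain
\begin{equation}\label{eq.sign}
T'_p=\epsilon\,T_p, \qquad \epsilon^2=1 .
\end{equation}
Finally, suppose that each $\m$ lies under exactly one prime of $\cO_E$. Then
each $\widehat\cO_\m\otimes\Q$ is a field, and the component of $\epsilon$ in this
field is $\pm1$. So $\epsilon\in\cO_p^\times$, and $T'_p=T_p$. This proves part
(iii), and completes the proof of Theorem \ref{thm.main}.

\subsection{Blow-up calculations}\label{sect.calculations}

It remains to prove Lemma \ref{lem.measures}. Let $Z$ be a smooth connected
projective variety. We say that a Hodge lattice $H$, with a pairing
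$\pair{\ }{\ }$ on it, is of \emph{type} $(Z,m)$ if there are morphisms
$\phi_1,\dots,\phi_m\colon H(Z)\to H$ which induce an isomorphism
$H(Z)^{\oplus m}\cong H$ and satisfy
$$\pair{\phi_kx}{\phi_ly}=
\begin{cases}
0 & \text{if } k+l\leq m,\\
(-1)^{k-1}\pair{x}{y} & \text{if } k+l=m+1.
\end{cases}$$
There is no condition when $k+l>m+1$.

\begin{lem}\label{lem.bundle}
Let $\pi\colon D\to Z$ be the projectivization of a vector bundle of rank $c$.
Then $H(D)$ is of type $(Z,c)$.
\end{lem}
\begin{proof}
Let $\xi$ be the relative hyperplane class, and put
$\phi_kx=\xi^{k-1}\pi^*x$. These maps give an isomorphism by the projective
bundle formula. For $x\in H^{2i}(Z)$ we have
$$\pair{\phi_kx}{\phi_ly}=(-1)^{i+k-1}\int_Z\pi_*(\xi^{k+l-2})\,x\,y .$$
Now use that $\pi_*\xi^a=0$ for $a<c-1$ and $\pi_*\xi^{c-1}=1$.
\end{proof}

\begin{lem}\label{lem.blowup}
Let $\widetilde W$ be the blow-up of a smooth connected projective variety $W$
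along a smooth connected subvariety $Z$ of codimension $c\geq1$. Then
$H(\widetilde W)$ is the orthogonal sum of $H(W)$ and a lattice of type
$(Z,c-1)$.
\end{lem}
\begin{proof}
Let $j\colon D\to\widetilde W$ be the inclusion of the exceptional divisor, and
define $\pi$ and $\xi$ as above. By the blow-up formula, $H(\widetilde W)$ is the
direct sum of the pull-back of $H(W)$ and the images of the maps
$$\phi_kx=j_*(\xi^{k-1}\pi^*x), \qquad 1\leq k\leq c-1.$$
The pull-back preserves the pairing. It is orthogonal on both sides to the image
of each $\phi_k$, because $\pi_*\xi^{k-1}=0$. The normal bundle of $D$ has first
Chern class $-\xi$, so for $x\in H^{2i}(Z)$ we have
$$\pair{\phi_kx}{\phi_ly}=-(-1)^{i+k}\int_Z\pi_*(\xi^{k+l-1})\,x\,y .$$
This is zero for $k+l\leq c-1$, and equals $(-1)^{k-1}\pair{x}{y}$ for $k+l=c$.
\end{proof}

\begin{lem}\label{lem.det}
If $H$ is of type $(Z,m)$ and $F$ is a multiplicity functor, then $\det F(H)$,
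with its induced form, has class $\delta_F(Z)^m$ in $\cP(A)$.
\end{lem}
\begin{proof}
The maps $\phi_k$ identify $\det F(H)$ with $(\det F(H(Z)))^{\otimes m}$, and we
must check that this identification respects the forms. Choose a basis of
$F(H(Z))\otimes_AK$, with Gram matrix $\Gamma$. In the induced basis of
$F(H)\otimes_AK$, the Gram matrix has zero blocks above the antidiagonal. Its
determinant is therefore that of $J\otimes\Gamma$, where $J$ is the antidiagonal
$m\times m$ matrix with entries $J_{k,m+1-k}=(-1)^{k-1}$. The product of these
entries is $(-1)^{m(m-1)/2}$, which is also the sign of the order-reversing
permutation. So $\det J=1$, and $\det(J\otimes\Gamma)=(\det\Gamma)^m$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem.measures}]
Bittner's theorem \cite{Bit} states that, as an abelian group, $\KVar$ is
generated by the classes of smooth connected projective varieties, subject only
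to the relations
$$[\widetilde W]-[D]=[W]-[Z]$$
for blow-ups as in Lemma \ref{lem.blowup}. By the last three lemmas,
$$\delta_F(\widetilde W)=\delta_F(W)\,\delta_F(Z)^{c-1}, \qquad
\delta_F(D)=\delta_F(Z)^c .$$
So $\delta_F$ extends to a homomorphism from the additive group of $\KVar$ to
$\cP(A)$. We have $\LL[W]=[\PP^1\times W]-[W]$ and
$\delta_F(\PP^1\times W)=\delta_F(W)^2$, so this homomorphism kills every
multiple of $\LL-1$. This proves (b).

In the same way, Lemmas \ref{lem.bundle} and \ref{lem.blowup} show that
$W\mapsto H(W)$ extends to a homomorphism from $\KVar$ to the Grothendieck group
of Hodge lattices under direct sum, and that this homomorphism kills the
multiples of $\LL-1$. Two Hodge lattices have the same class in that group
exactly when they become isomorphic after adding a common summand. This proves
(a).
\end{proof}

\section{A remark on non-maximal orders}\label{sect.remark}

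We do not know whether L-equivalent K3 surfaces are derived equivalent for an
arbitrary order $\cO$. The proof does show where a counterexample would have to
lie.

In every case there is a rational Hodge isometry which identifies $T_X$ with
$T_Y$ at all primes not dividing $[\cO_E:\cO]$. At each of the remaining primes,
the two lattices differ by a unit $u$ as in \eqref{eq.local} and \eqref{eq.unit}.
If $E$ is totally real and the index is odd, then by \eqref{eq.sign} they differ
only by a choice of signs, one for each prime of $\cO_E$ dividing the index. The
only choices that matter are the relative signs at primes lying over the same
maximal ideal of $\cO$.

The obstacle to going further is the failure of cancellation over $\cO$. If $I$
is an invertible ideal of $\cO$ and $I\cO_E$ is principal, then
$I\oplus\cO_E\cong\cO\oplus\cO_E$ even when $I$ is not principal. The modules
$\Hom(T_X,H(W))$ need not be projective over $\cO$, which is why we extended them
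to $\cO_E$ before taking determinants, and this step loses the class of $I$.

\end{document}
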